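\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\newtheorem*{example}{Example}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title{Cube roots and fourth roots in Chowla's cosine problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite symmetric subset of an abelian group $G$ with $\wh{1_A}\geq -K$, where $K\geq 1$. We prove the following.
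\begin{enumerate}
\item $A$ differs from a union of $O(K)$ subgroups in $O(K^4)$ elements, and one subgroup suffices if $|A|=\Omega(|G|)$. The exponent $4$ in the latter statement is best possible.
\item If $G=\Z$ then $|A|=O(K^3)$. This bound extends to almost boolean functions, and for those it is best possible.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a discrete abelian group, and integrals over its dual $\wh{G}$ are taken against the Haar probability measure $\mu$. A real, even, finitely supported function $f$ on $G$ has a real Fourier transform $\wh{f}(\gamma):=\sum_x f(x)\overline{\gamma(x)}$, and we put
\[
M_G(f):=\sup_{\gamma\in\wh{G}}-\wh{f}(\gamma)\quad\text{and}\quad M_G(A):=M_G(1_A).
\]

Chowla \cite{Cho} asked how small $M_\Z(A)$ can be in terms of $|A|$. Bourgain \cite{Bou} and Ruzsa \cite{Ruz} proved superlogarithmic lower bounds. Polynomial bounds were found independently by Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} and by Bedert \cite{Bed}, whose exponents are $1/10-o(1)$ and $1/5-o(1)$ respectively. The strongest bound we know of is due to Shankar.

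\begin{theorem}[{\cite[Theorem 1.1]{Sha}}]
If $A\subset\Z\setminus\{0\}$ is finite, non-empty and symmetric, then $M_\Z(A)=\Omega((|A|/\log|A|)^{1/4})$.
\end{theorem}

We raise the exponent.

\begin{theorem}\label{thm.Z}
If $A\subset\Z\setminus\{0\}$ is finite, non-empty and symmetric, then
\[
M_\Z(A)=\Omega(|A|^{1/3}).
\]
\end{theorem}

In a general group finite subgroups have non-negative Fourier transform, and Sanders \cite{San} showed that they are essentially the only obstruction. His main theorem states that if $G$ is finite and $A$ has density $\delta$ then $M_G(A)$ is at least a power of $|A\triangle H|$ for some subgroup $H$. The exponent he obtains is $\delta/5$. We find the optimal exponent.

\begin{theorem}\label{thm.dense}
Let $G$ be a finite abelian group, let $A\subset G$ be symmetric with $|A|\geq\delta|G|$, and let $K\geq\max\{1,M_G(A)\}$. Then some subgroup $H\leq G$ has
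\[
|A\triangle H|=O(K^4+\delta^{-1}K^3).
\]
Conversely, there are arbitrarily large $G$ and symmetric $A\subset G$ with $|A|\geq|G|/2$ and $M_G(A)\leq|G|^{1/4}$, such that $|A\triangle H|=\Omega(|G|)$ for every $H\leq G$.
\end{theorem}

The exponent $1/4$ is familiar from graph theory. Sharpening \cite{JMTZ}, Yip \cite[Theorem 1.7]{Yip} showed that an $n$-vertex graph which is $\Omega(n^2)$ edits from every disjoint union of cliques has an eigenvalue $-\Omega(n^{1/4})$, and graphs of de Caen \cite{dC} show that this is sharp. That corresponds to the range $|A\triangle H|=\Omega(|G|)$. In Theorem \ref{thm.dense} the error does not depend on $|G|$ at all.

With no density hypothesis, \cite[Theorem 1.4]{San} approximates $A$ by a union of subgroups with error $\exp(K^{O(1)})$. We make the error polynomial, which in particular solves the problem posed in \cite[\S8]{San}.

\begin{theorem}\label{thm.general}
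Let $G$ be an abelian group, let $A\subset G$ be finite and symmetric, and let $K\geq\max\{1,M_G(A)\}$. Then there is a set $\cH$ of $O(K)$ finite subgroups, any two of which meet in $O(K)$ elements, such that
\[
|A\triangle\textstyle\bigcup\cH|=O(K^4).
\]
\end{theorem}

Theorem \ref{thm.dense} is deduced from this without loss, so here too the exponent $4$ is optimal.

We return to the integers. Chowla conjectured that $M_\Z(A)=\Omega(|A|^{1/2})$. A machine-found counterexample, formalized in Lean, was reported in November 2026 \cite{Epo}; we have not seen that construction. We do not determine the true order for sets. We do determine it for functions which are \emph{$(\epsilon,2)$-almost boolean} in the sense of \cite{San}, meaning that $\|f-1_A\|_{\ell^2}\leq\epsilon\|f\|_{\ell^2}$ for some set $A$.

\begin{theorem}\label{thm.almost}
Let $\mathcal{F}_\epsilon$ be the set of non-zero, even, finitely supported, $(\epsilon,2)$-almost boolean functions $f:\Z\to[-2,2]$ with $f(0)=0$, and write $N(f):=\sum_xf(x)^2$.
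\begin{enumerate}
\item There is an absolute $\epsilon>0$ such that $M_\Z(f)=\Omega(N(f)^{1/3})$ for all $f\in\mathcal{F}_\epsilon$.
\item For every $\epsilon>0$ there are $[0,1]$-valued $f\in\mathcal{F}_\epsilon$ with $N(f)$ arbitrarily large and $M_\Z(f)=O_\epsilon(N(f)^{1/3})$.
\end{enumerate}
\end{theorem}

The first part contains Theorem \ref{thm.Z}. It also covers cosine polynomials whose coefficients lie in a sufficiently short fixed interval about $1$. Ruzsa asked about such polynomials, and \cite[\S1]{Bed} records only a logarithmic bound for them.

The paper runs as follows. \S\ref{sec.basic} contains the idea common to all our lower bounds. In \S\S\ref{sec.sub}--\ref{sec.groups} we use it to prove Theorems \ref{thm.dense} and \ref{thm.general}, and in \S\S\ref{sec.square}--\ref{sec.lower} to prove Theorem \ref{thm.almost}(1). The construction for Theorem \ref{thm.almost}(2) occupies \S\S\ref{sec.model}--\ref{sec.upper} and can be read independently. What remains open is discussed in \S\ref{sec.end}.

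\section{A basic estimate}\label{sec.basic}

Until the end of the proof of Theorem \ref{thm.general} we assume that $0_G\notin A$, that $K\geq1$, and that
\[
F:=K+\wh{1_A}>0.
\]
This is harmless, since we may delete $0_G$ and treble $K$. The function $F$ is even with $\int F=K$, and it is the transform of $1_A+K1_{\{0_G\}}$. Writing $\kappa:=K^2-K$, we therefore have
\begin{equation}\label{eq.conv}
F\ast F=F+\kappa\quad\text{and}\quad F\ast F\ast F\geq F,
\end{equation}
and for each finite subgroup $H$,
\begin{equation}\label{eq.mass}
\int_{H^\perp}F=\frac{|A\cap H|+K}{|H|}\leq1+\frac{K}{|H|}.
\end{equation}

We shall use (\ref{eq.conv}) to show that three quantities are pairwise almost negatives of one another. They must then all be small, because in a real Hilbert space
\begin{equation}\label{eq.three}
|a|^2+|b|^2+|c|^2\leq|a+b|^2+|b+c|^2+|c+a|^2,
\end{equation}
the difference being $|a+b+c|^2$.

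Let $\nu_r$ be the measure on $\{\alpha\in\wh{G}^r:\alpha_1+\dots+\alpha_r=0\}$ with density $F(\alpha_1)\cdots F(\alpha_r)$. It is invariant under all permutations of the coordinates. The measure $\nu_3$ is also central to \cite{Sha}.

\begin{lemma}\label{lem.flat}
Put $s(\alpha,\beta):=(F(\beta)-F(\alpha+\beta))/(F(\beta)+F(\alpha+\beta))$. Then
\[
\iint F(\alpha)F(\beta)F(\alpha+\beta)s(\alpha,\beta)^2d\alpha\,d\beta\leq\int s(\alpha_1,\alpha_2)^2d\nu_4\leq8K^4.
\]
\end{lemma}
\begin{proof}
For $\alpha_1+\dots+\alpha_4=0$ write $e_i=F(\alpha_i)$, and for $j\in\{2,3,4\}$ write $d_j=F(\alpha_1+\alpha_j)$ and $s_j=s(\alpha_1,\alpha_j)$. Note that $d_4=F(\alpha_2+\alpha_3)$. With $\alpha_1$ and $\alpha_2$ fixed, (\ref{eq.conv}) gives
\[
\int e_3e_4\,d\alpha_3=d_2+\kappa\quad\text{and}\quad\int e_3d_4\,d\alpha_3=e_2+\kappa.
\]
The first of these yields the first inequality of the lemma. Together they give
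\[
\iiint e_1e_3(e_2e_4-d_2d_4)s_2=\kappa\iint e_1(e_2-d_2)s_2\leq2K^4,
\]
and by symmetry the same bound holds with $s_4$ in place of $s_2$. Now
\[
s_2+s_4=\frac{2(e_2e_4-d_2d_4)}{(e_2+d_2)(e_4+d_4)},
\]
so $e_2e_4(s_2+s_4)^2\leq2(e_2e_4-d_2d_4)(s_2+s_4)$. Hence $\int(s_2+s_4)^2d\nu_4\leq8K^4$. By symmetry this holds for each pair from $s_2,s_3,s_4$, and (\ref{eq.three}) finishes the proof.
\end{proof}

\section{Subgroups in the spectrum}\label{sec.sub}

Fix a sufficiently small absolute constant $\eta>0$. Let $\cH$ be the set of all finite subgroups $H\leq G$ with
\begin{equation}\label{eq.defH}
|H|\geq\eta^{-1}K^3\quad\text{and}\quad\int_{H^\perp}\big|F-|H|\big|\leq\frac1{10}.
\end{equation}
We show first that these subgroups account for all but $O(K^4)$ of $\int F^2$. The step from an almost closed set to a subgroup is a standard argument, going back to Fournier \cite{Fou}.

\begin{lemma}\label{lem.cover}
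There is a set $Z\subset\wh{G}$ with $\int_ZF^2=O(K^4)$ such that every $\alpha\notin Z$ lies in $H^\perp$ for some $H\in\cH$ with $F(\alpha)\leq2|H|$.
\end{lemma}
\begin{proof}
In this proof implied constants do not depend on $\eta$. Call a quadruple with sum zero \emph{flat} if all the $F(\alpha_i)$ and all the $F(\alpha_i+\alpha_j)$ with $i\neq j$ lie within $\eta F(\alpha_1)$ of $F(\alpha_1)$. If it is not flat then $|s(\alpha_i,\alpha_j)|>\eta/10$ for some $i\neq j$. Let $w(\alpha)$ be the integral of $F(\alpha_2)F(\alpha_3)F(\alpha_4)$ over the non-flat quadruples with $\alpha_1=\alpha$. By Lemma \ref{lem.flat} we have $\int Fw=O(\eta^{-2}K^4)$. Thus
\[
Z:=\{F<2\eta^{-1}K^3\}\cup\{w>\eta F\}
\]
has $\int_ZF^2=O(\eta^{-3}K^4)$.

Fix $\alpha\notin Z$, put $T:=F(\alpha)$, and let
\[
B:=\{\beta:|F(\beta)-T|\leq\eta T\text{ and }|F(\alpha+\beta)-T|\leq\eta T\}.
\]
Then $B=-\alpha-B$, and $\mu(B)\leq(1+O(\eta))/T$ because $F\ast F(\alpha)\leq(1+\eta)T$. By (\ref{eq.conv}) the flat quadruples with $\alpha_1=\alpha$ have weight at least $(1-\eta)T$. In each of them $\alpha_2$, $\alpha_3$ and $\alpha_2+\alpha_3=-\alpha-\alpha_4$ lie in $B$. Hence
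\[
\int_B\mu(B\cap(B-t))\,dt\geq(1-O(\eta))T^{-2}.
\]
It follows that $\mu(B)=(1+O(\eta))/T$, and that $\Delta(t):=\mu(B\setminus(B-t))/\mu(B)$ has average $O(\eta)$ on $B$. So $B':=\{t\in B:\Delta(t)\leq\sqrt\eta\}$ has measure $(1-O(\sqrt\eta))\mu(B)$.

The function $\Delta$ is continuous, even and subadditive. Put $V:=\{\Delta<1/2\}$. If $t\in V$ then $B'$ meets $B'-t$, and so $\Delta(t)\leq2\sqrt\eta$. Therefore $V$ is an open subgroup containing $B'$. Since $\int(1-\Delta)=\mu(B)$, we have $\mu(V)=(1+O(\sqrt\eta))/T$. Thus $V=H^\perp$ for a subgroup $H$ of order $(1+O(\sqrt\eta))T$. Also $\alpha\in V$, since $B'$ meets $-\alpha-B'$.

Finally $F=(1+O(\sqrt\eta))|H|$ on $B'$, so $\int_{V\setminus B'}F=O(\sqrt\eta)$ by (\ref{eq.mass}). Hence $\int_V|F-|H||=O(\sqrt\eta)$, and $H\in\cH$.
\end{proof}

For $H\in\cH$ let $V_H$ be the set of elements of $H^\perp$ which annihilate no other member of $\cH$. Part (1) below is close to a claim in \cite[\S7]{San}, and cubes are used in \cite{JMTZ} much as in part (4).

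\begin{lemma}\label{lem.H}
For distinct $H,H'\in\cH$ we have \textup{(1)} $|H\cap H'|\leq5K$. Moreover $|\cH|\leq2K$, and each $H\in\cH$ satisfies \textup{(2)} $\mu(V_H)\geq\frac9{10}\mu(H^\perp)$; \textup{(3)} $F\geq|H|/2$ on $H^\perp$; and \textup{(4)} $|H\setminus A|=O(K^3)$.
\end{lemma}
\begin{proof}
(1) We may assume $H'\not\subset H$, so that $H^\perp\setminus H'^\perp$ is at least half of $H^\perp$. By (\ref{eq.defH}) the integral of $F$ over $H^\perp\cup H'^\perp\subset(H\cap H')^\perp$ is at least $0.4+0.9$. Now apply (\ref{eq.mass}) to $H\cap H'$.

(2) By (1), $\mu(H^\perp\cap H'^\perp)=|H\cap H'|/|H||H'|\leq5\eta K^{-2}\mu(H^\perp)$. So (2) holds relative to any subfamily with at most $3K$ members. The corresponding sets $V_H$ are disjoint, and $F$ has integral at least $0.8$ on each. As $\int F=K$, the subfamily has at most $5K/4$ members. Hence $|\cH|\leq2K$, and (2) holds for $\cH$ itself.

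(3) On $H^\perp$ write $\min\{F,|H|\}=|H|-u$, so that $u\geq0$ and $\int_{H^\perp}u\leq1/10$. For $\gamma\in H^\perp$,
\[
F(\gamma)+\kappa\geq\int_{H^\perp}(|H|-u(\beta))(|H|-u(\gamma-\beta))\,d\beta\geq\tfrac45|H|,
\]
while $\kappa\leq\eta|H|$.

(4) Let $r=|H\setminus A|$, and let $m$ be the mean on $H$ of $f=1_A+K1_{\{0_G\}}$. Then $|m-1|\leq1/10$ and $|H|(1-m)\leq r$. As a function on $H$, $f-m$ has non-negative Fourier transform, and so does its cube. Therefore
\[
0\leq\sum_{x\in H}(f(x)-m)^3\leq K^3+r/100-(r-1)(9/10)^3.\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{thm.dense} and \ref{thm.general}}\label{sec.groups}

We know that $\bigcup\cH$ is almost contained in $A$, so it remains to compare sizes. This has to be done with additive error $O(K^4)$, which is possible because Lemma \ref{lem.flat} controls the variance of $F$ on each $H^\perp$.

\begin{proof}[Proof of Theorem \ref{thm.general}]
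For $H\in\cH$ let $F_H:=\min\{F,2|H|\}$ on $H^\perp$, and put
\[
v_H:=\int_{H^\perp}F_H^2-|H|\Big(\int_{H^\perp}F_H\Big)^2.
\]
By Lemma \ref{lem.H}(3), for $\alpha,\beta\in H^\perp$ we have
\[
F(\alpha)F(\beta)F(\alpha+\beta)s(\alpha,\beta)^2\geq2^{-7}|H|(F_H(\beta)-F_H(\alpha+\beta))^2.
\]
By Lemma \ref{lem.H}(2), every non-trivial character $\chi$ of $H^\perp$ has $\int_{V_H}(1-\Re\chi)\geq0.8/|H|$. Expanding $F_H$ in these characters gives
\[
|H|\int_{V_H}\int_{H^\perp}(F_H(\beta)-F_H(\alpha+\beta))^2d\beta\,d\alpha\geq v_H.
\]
The $V_H$ are disjoint, so $\sum_Hv_H=O(K^4)$ by Lemma \ref{lem.flat}. By Parseval's theorem, Lemma \ref{lem.cover} and (\ref{eq.mass}),
\[
|A|\leq\int F^2\leq\sum_{H}\int_{H^\perp}F_H^2+O(K^4)\leq\sum_H(|H|+3K+v_H)+O(K^4).
\]
Lemma \ref{lem.H} gives $\sum_H|H|\leq|\bigcup\cH|+O(K^3)$, so $|A|\leq|\bigcup\cH|+O(K^4)$. It also gives $|\bigcup\cH\setminus A|=O(K^4)$, and the theorem follows.
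\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.dense}]
Take $\cH$ from Theorem \ref{thm.general}. If $|\bigcup\cH|<|A|/2$ then $|A|=O(K^4)$ and the trivial subgroup will do. Otherwise the largest $H\in\cH$ has $|H|=\Omega(\delta|G|/K)$. Every other $H'\in\cH$ then has $|H'|\leq|G||H\cap H'|/|H|=O(\delta^{-1}K^2)$, and there are $O(K)$ of them. This proves the first assertion. The second is given by the example below.
\end{proof}

Like de Caen's graphs, the example comes from Kerdock codes. Their $\Z/4\Z$-linearity \cite{HKCSS} is what places it in an abelian group.

\begin{example}
Let $q$ be an odd power of $2$. Let $\mathcal{Q}$ be the additive group of maps $Q:\F_q\to\Z/4\Z$ for which there is an $a\in\F_q$ with
\[
Q(x+y)=Q(x)+Q(y)+2\operatorname{Tr}(axy)\quad\text{for all }x,y.
\]
Each $a$ arises from exactly $q$ maps. (To find one, lift the matrix of the bilinear form to a symmetric integer matrix $B$ and take $x^TBx$ modulo $4$.) Put $G:=\mathcal{Q}\times\Z/4\Z$, of order $4q^2$, and let $R$ be the subgroup of order $4q$ where $a=0$. Define
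\[
u(Q,c):=\sqrt{2/q}\;\Re\sum_{x\in\F_q}i^{c+Q(x)}.
\]
The summands are distinct non-trivial characters of $G$, so $u$ is even and $\wh{u}\geq0$.

If $a\neq0$ then $|\sum_xi^{Q(x)}|^2=\sum_{x,y}i^{Q(y)}(-1)^{\operatorname{Tr}(axy)}=q$. The Gaussian integers of norm $q$ are $(\pm1\pm i)\sqrt{q/2}$, so $u=\pm1$ off $R$. On $R$ the function $u$ vanishes except at $0_G$ and $z:=(0,2)$, where it is $\sqrt{2q}$ and $-\sqrt{2q}$ respectively. Thus $A:=R\cup\{u=1\}$ satisfies
\[
2\cdot1_A=1+1_R+u-\sqrt{2q}\,(1_{\{0_G\}}-1_{\{z\}}).
\]
Consequently $|A|\geq|G|/2$ and $M_G(A)\leq\sqrt{2q}=|G|^{1/4}$. If $H$ has index at least $4$ then $|A\setminus H|\geq|G|/4$. If $H$ has index at most $2$ then at most two characters are trivial on it, so $\sum_Hu=o(|G|)$ and $|H\setminus A|\geq(1/4-o(1))|G|$.
\end{example}

\section{An odd square function}\label{sec.square}

To pass from $K^4$ to $K^3$ we shall use $\nu_3$ in place of $\nu_4$. For this we need an \emph{odd} function which has the same spectrum as $F$ and is large where $F$ is large. On the circle, differentiation provides one.

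Let $F$ be any positive even trigonometric polynomial on $\R/2\pi\Z$, and write $K:=\int F$ and $N:=\int(F-K)^2$. Let $F_t$ be the solution of $\partial_tF_t=\frac12F_t''$ with $F_0=F$, so that the coefficient at frequency $x$ is multiplied by $e^{-tx^2/2}$. Define $D:\R/2\pi\Z\to L^2(0,\infty)$ by
\[
D(\theta):=(t\mapsto F_t'(\theta)).
\]
Then $D$ is odd, and $\int|D|^2=N$ by Parseval's theorem. The function $|D|$ is a Littlewood--Paley square function, and the second estimate below is of a classical kind; see \cite{Ste}.

\begin{lemma}\label{lem.square}
We have $\int F^{3/2}|D|^{1/2}\geq N/16$, and $\int\min\{|D|,T\}^2=O(TK)$ for all $T>0$.
\end{lemma}
\begin{proof}
Let $\tau>0$ and put
\[
q_t:=\tau+\int_t^\infty(F_u')^2du,\qquad r_t:=\Big(\int_t^\infty(F_u'')^2du\Big)^{1/2},\qquad\rho:=F_tq_t^{-1/2}.
\]
Differentiating, and integrating by parts in $\theta$, we get
\[
-\frac{d}{dt}\int F_t^{3/2}q_t^{1/4}=\int\Big(\frac38\rho^{-1/2}+\frac14\rho^{3/2}\Big)(F_t')^2+\frac3{16}\int F_t^{1/2}q_t^{-3/4}q_t'F_t'.
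\]
By the Cauchy--Schwarz inequality $|q_t'|\leq2q_t^{1/2}r_t$. So the last integrand has modulus at most $2\rho^{1/2}|F_t'|r_t\leq\rho(F_t')^2+r_t^2$. Since $\rho^{-1/2}+\rho^{3/2}\geq1+\rho$, we conclude that
\[
-\frac{d}{dt}\int F_t^{3/2}q_t^{1/4}\geq\frac14\int(F_t')^2-\frac3{16}\int r_t^2.
\]
For $x\neq0$ we have $\int_0^\infty x^2e^{-tx^2}dt=\int_0^\infty tx^4e^{-tx^2}dt=1$. Hence $\int(F_t')^2$ and $\int r_t^2$ both have integral $N$ over $t>0$. Integrating in $t$ and letting $\tau\to0$ gives the first estimate.

For the second, let $\phi(0)=\phi'(0)=0$ and $\phi''=1_{[0,T]}$, so that $0\leq\phi(y)\leq Ty$ for $y\geq0$. Then $-\frac{d}{dt}\int\phi(F_t)=\frac12\int_{F_t\leq T}(F_t')^2$. Therefore the integral of $|D|^2$ over $\{\sup_tF_t\leq T\}$ is at most $2TK$. The complement of this set has measure $O(K/T)$ by the Hardy--Littlewood maximal inequality.
\end{proof}

\section{Proof of Theorem \ref{thm.almost}(1)}\label{sec.lower}

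Let $f\in\mathcal{F}_\epsilon$, where $\epsilon$ is a small constant on which the implied constants below do not depend. Put $N:=N(f)$, $K:=2M_\Z(f)$ and $F:=K+\wh{f}>0$. The coefficients of the non-negative function $M_\Z(f)+\wh{f}$ are bounded by its mean, and $\max|f|\geq1/2$, so $K\geq1$. We want $N=O(K^3)$, so we may assume $K^2\leq N$. Then $\int F^2\leq2N$.

By Lemma \ref{lem.square} and the Cauchy--Schwarz inequality, $\int F|D|\geq N/512$. Since $\int\max\{F,|D|\}^2\leq3N$, a second application gives $\int\min\{F,|D|\}^2=\Omega(N)$.

Put $T:=\epsilon^2N/K$ and $\wt{D}:=D1_{\{|D|>T\}}$, which is again odd. Then $\int|\wt{D}|\leq N/T=\epsilon^{-2}K$, and $\|D-\wt{D}\|_2=O(\epsilon\sqrt N)$ by Lemma \ref{lem.square}. In particular, for $\epsilon$ small enough,
\begin{equation}\label{eq.overlap}
\int\min\{F,|\wt{D}|\}^2=\Omega(N).
\end{equation}

For any set $A$ we have $|f^2-f|\leq3|f-1_A|$. So, with $\kappa=K^2-K$, Parseval's theorem gives
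\[
\|F\ast F-F-\kappa\|_2=\|F\ast D-D\|_2=\|f^2-f\|_{\ell^2}\leq3\epsilon\sqrt N.
\]
Convolution with $F$ has norm at most $2$ on odd functions in $L^2$, so also $\|F\ast\wt{D}-\wt{D}\|_2=O(\epsilon\sqrt N)$.

Now let $w:=\wt{D}/F$, and let $s(\theta)$ be the point of the unit ball of $L^2(0,\infty)$ nearest to $w(\theta)$. Both functions are odd. Write $w_i=w(\alpha_i)$ and $s_i=s(\alpha_i)$. The nearest-point map $\pi$ onto a closed convex set satisfies $|\pi a-\pi b|^2\leq\langle a-b,\pi a-\pi b\rangle$. Taking $a=w_1$ and $b=-w_2$, and using (\ref{eq.three}) and the symmetry of $\nu_3$, we get
\[
\int|s_1|^2d\nu_3\leq\int|s_1+s_2|^2d\nu_3\leq\int\langle w_1+w_2,s_1+s_2\rangle d\nu_3=2\int\langle w_1+w_2,s_1\rangle d\nu_3.
\]
The left-hand side is
\[
\int F\cdot(F\ast F)|s|^2\geq\int\min\{F,|\wt{D}|\}^2-O(\epsilon N).
\]
Since $F\ast\wt{D}$ is odd and $|s|\leq1$, the right-hand side is
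\[
2\int\big\langle(F\ast F)\wt{D}-F\cdot(F\ast\wt{D}),s\big\rangle\leq2\kappa\int|\wt{D}|+O(\epsilon N)\leq2\epsilon^{-2}K^3+O(\epsilon N).
\]
By (\ref{eq.overlap}), a small enough absolute $\epsilon$ gives $N=O(K^3)$. This proves Theorem \ref{thm.almost}(1), and with it Theorem \ref{thm.Z}.\qed

\section{Functions with definite coefficients}\label{sec.model}

We now begin the construction. Write $e(t):=e^{2\pi it}$. Call a finite abelian group $\Gamma$ \emph{elementary} if it is a product of groups of prime order. For $\Psi$ on $\R^d\times\Gamma$ and $\chi\in\wh\Gamma$ put $\Psi_\chi(y):=\E_{z\in\Gamma}\Psi(y,z)\overline{\chi(z)}$, and use the same notation for functions on $\Gamma$. Integrals over $\R^d\times\Gamma$ use the uniform probability measure on $\Gamma$. A continuous compactly supported function on $\R^d$ is \emph{definite} if its Fourier transform is everywhere non-negative or everywhere non-positive.

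In this section we build an almost boolean function whose coefficients are all definite. In the next we correct their signs.

\begin{proposition}\label{prop.model}
For every large $n$ there are an elementary group $\Gamma$ and a continuous $\Psi:\R\times\Gamma\to[0,1]$, vanishing for $|y|\geq2$, such that every $\Psi_\chi$ is definite, $\wh{\Psi_1}\geq0$, and
\[
\int\Psi=\Omega(n^{-100}),\qquad\int\Psi^2\geq(1-O(1/n))\int\Psi.
\]
\end{proposition}

We need two lemmas. The first gives disjoint sets of prescribed sizes whose Fourier coefficients have almost proportional moduli.

\begin{lemma}\label{lem.sets}
Let $g_k=g_{-k}>0$ for $|k|\leq2L$, and let $\tau>0$. There are an elementary group $\Gamma_0$, disjoint sets $E_k=-E_{-k}\subset\Gamma_0$, a number $\rho\in(0,\tau)$, and reals $c_\chi=c_{\bar\chi}$ and $v_\chi=-v_{\bar\chi}\in[-\frac12,\frac12]$, with $c_1=0$ and $\sum_\chi c_\chi^2\leq2\rho$, such that for all $k$
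\[
|\E1_{E_k}-\rho g_k^2|\leq\tau\rho\quad\text{and}\quad\sum_\chi|(1_{E_k})_\chi-c_\chi g_ke(kv_\chi)|^2\leq\tau\rho.
\]
\end{lemma}
\begin{proof}
Let $P\to\infty$ and choose primes $p_k=p_{-k}\sim P/g_k$. Put $\Pi:=\prod_kp_k$, fix a prime $q>4L$, and let $\Gamma_0:=\F_3\times\F_q\times\prod_l\F_{p_l}^3$. For $k\neq l$ let
\[
D_{k,l}:=\{(a,b,t)\in\F_{p_l}^3:ab=(k-l)t\},
\]
and let $D_{l,l}:=\{0\}$. For $\sigma\neq0$ in $\F_{p_l}$, summing over $b$ shows that
\[
\sum_{(a,b,t)\in D_{k,l}}e\Big(-\frac{\alpha a+\beta b+\sigma t}{p_l}\Big)=e\Big(\frac{(k-l)\alpha\beta\sigma^{-1}}{p_l}\Big)\cdot\begin{cases}p_l&k\neq l,\\1&k=l.\end{cases}
\]
Put $D_k:=\{1\}\times\{k\}\times\prod_lD_{k,l}$, which has size $(\Pi/p_k)^2$. Call $\chi$ \emph{generic} if it has $\sigma\neq0$ in every factor $\F_{p_l}^3$. For generic $\chi$ we then have $\sum_{D_k}\bar\chi=\omega_\chi e(kv_\chi)\Pi/p_k$, where $|\omega_\chi|=1$ and neither $\omega_\chi$ nor $v_\chi$ depends on $k$. A proportion $1-o(1)$ of the characters are generic. So by Parseval's theorem the others carry a proportion $o(1)$ of $\|1_{D_k}\|_2^2$.

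Let $E_k:=D_k\cup-D_{-k}$ and $\rho:=2\Pi^2/P^2|\Gamma_0|$. Put $c_\chi:=2\Pi\,\Re\omega_\chi/P|\Gamma_0|$ for generic $\chi$, and $c_\chi=v_\chi=0$ otherwise. Then $\E1_{E_k}=\rho(P/p_k)^2$, and $(1_{E_k})_\chi=c_\chi(P/p_k)e(kv_\chi)$ for generic $\chi$. The lemma follows for large $P$.
\end{proof}

The second lemma repairs an $\ell^2$ error in the coefficients at a uniform cost. Its proof is the iteration of de Leeuw, Kahane and Katznelson \cite{dLKK}.

\begin{lemma}\label{lem.repair}
Let $\Gamma$ be a finite abelian group and $c\in(0,1]$. Let $x_\chi=x_{\bar\chi}\in\R$ and $\ell_\chi=\ell_{\bar\chi}\geq0$ satisfy $\sum_\chi((1+c)\ell_\chi-|x_\chi|)_+^2\leq\tau^2$. Then there is a real even $C$ on $\Gamma$ with $\|C\|_\infty=O(\tau/c^2)$ and $|x_\chi+C_\chi|\geq\ell_\chi$ for all $\chi$.
\end{lemma}
\begin{proof}
Let $B:=\{\chi:|x_\chi|<(1+c/2)\ell_\chi\}$, so that $\sum_B\ell_\chi^2\leq4\tau^2/c^2$. By Khintchine's inequality there are signs, equal at $\chi$ and $\bar\chi$, for which $R:=\sum_B\pm4\ell_\chi\chi$ has $\|R\|_4=O(\tau/c)$. For every $\chi$ we have $|x_\chi+R_\chi|\geq(1+c/2)\ell_\chi$.

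Let $C'$ be $R$ truncated at heights $\pm h$. Then $\|R-C'\|_2\leq\|R\|_4^2/h\leq\tau/8$ for some $h=O(\tau/c^2)$. So the numbers $x_\chi+C'_\chi$ satisfy the hypothesis with $c/2$ and $\tau/8$ in place of $c$ and $\tau$. Iterate, and let $C$ be the sum of the corrections. It converges because $\tau/c^2$ halves at each step.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.model}]
Fix a smooth, even, non-zero $g:\R\to[0,1]$ supported in $[-1,1]$ with $\wh{g}\geq0$. Let $h:\R\to[0,1]$ be smooth and even, with $h=1$ for $|y|\leq n^{-2}-n^{-3}$, $h=0$ for $|y|\geq n^{-2}$, and $h^{(j)}=O_j(n^{3j})$. Put
\[
L:=n^4,\qquad J:=L\int h\sim2n^2,\qquad\lambda:=n^{-100},\qquad g_k:=g(k/L)+1/n.
\]
Apply Lemma \ref{lem.sets} with $\tau$ sufficiently small in terms of $n$. We measure errors in the norm
\[
\|\Phi\|:=\max_{j\leq2}\sup_{|y|\leq1}(\E_z|\partial_y^j\Phi(y,z)|^2)^{1/2}.
\]

\emph{Step 1: a sparse function.} Let
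\[
X(y,z):=g(y)\sum_kh(y-k/L)g_k^{-1}1_{E_k}(z).
\]
This takes values in $[0,1]$ and is invariant under $(y,z)\mapsto(-y,-z)$. By Poisson summation,
\[
\sum_{k\in\Z}h(y-k/L)e(kv)=L\sum_{j\in\Z}\wh{h}(L(v+j))e(L(v+j)y).
\]
For $|v|\leq1/2$ the terms with $j\neq0$ contribute $O(n^{-100})$, as do their first two derivatives. Therefore, with $m:=X_1$ and
\[
U(y,z):=\sum_\chi c_\chi L\wh{h}(Lv_\chi)g(y)e(Lv_\chi y)\chi(z),
\]
we have $\|X-m-U\|=O(\sqrt\rho\,n^{-100})$. Note that $U$ is real and has mean zero in $z$.

In the same way $\sum_kh(y-k/L)g_k=L(h\ast g)(y)+J/n+O(n^{-100})$ for $|y|\leq1$, with two derivatives. Hence $\|m-\rho Jg^2\|=O(\rho J/n)$. The disjointness of the $E_k$ gives
\[
\E_zX^2=\rho J(g^2+O(1/n))\quad\text{and}\quad\|X-m\|^2=O(\rho Jn^{12}).
\]

\emph{Step 2: a union of independent copies.} Let $M:=\lceil\lambda/\rho J\rceil$ and $\Gamma:=\Gamma_0^M$. Write $X^i$ and $U^i$ for $X$ and $U$ evaluated at $(y,z_i)$, and put
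\[
Y:=1-\prod_{i\leq M}(1-X^i),\qquad\Phi:=\sum_iU^i-\sum_{i<j}U^iU^j.
\]
Since $Y_1=1-(1-m)^M$ and $Y^2\geq\max_i(X^i)^2\geq\sum_i(X^i)^2-\sum_{i<j}X^iX^j$, we have
\begin{equation}\label{eq.Y}
\|Y_1-\lambda g^2\|=O(\lambda/n)\quad\text{and}\quad\int Y^2\geq\lambda\int g^2-O(\lambda/n).
\end{equation}
Next,
\[
Y-Y_1=-\sum_{\emptyset\neq I\subset\{1,\dots,M\}}(1-m)^{M-|I|}\prod_{i\in I}(m-X^i).
\]
The terms are orthogonal in $z$, as are their derivatives in $y$. Those with $|I|=r$ therefore have total norm $O(r^2\omega^r)$, where $\omega:=\sqrt M\|X-m\|=O(\lambda^{1/2}n^6)$. We discard the terms with $r\geq3$. In the others we use $\|(1-m)^{M-r}-1\|=O(\lambda)$ and $\sqrt M\|X-m-U\|=O(\lambda^{3/2})$. This gives
\begin{equation}\label{eq.Phi}
\|Y-Y_1-\Phi\|=O(\lambda^{3/2}n^{18}).
\end{equation}

\emph{Step 3: making the coefficients definite.} Let $\Lambda(y):=(1-|y|/2)_+^2$. Then $\wh\Lambda(\xi)=8(u-\sin u)/u^3$ with $u=4\pi\xi$, so $\wh\Lambda(\xi)=\Omega(1/(1+\xi^2))$. Put $\|a\|_*:=\sup|\wh{a}|/\wh\Lambda$. For smooth $a$ supported in $[-1,1]$ we have
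\[
|a(0)|\leq\|a\|_*=O(\|a\|_2+\|a''\|_2).
\]
So by (\ref{eq.Phi}) the numbers $\epsilon_\chi:=2\|Y_\chi-\Phi_\chi\|_*$, for $\chi\neq1$, have $\ell^2$ norm $O(\lambda^{3/2}n^{18})$.

Each $\Phi_\chi$ is a real multiple of $g(y)^re(vy)$ for some $r\in\{1,2\}$ and $|v|\leq L$. Hence there is a $V$ with $2\leq V=O(n^8)$ such that $\wh{\Phi_\chi}/\wh\Lambda$ always lies between $0$ and $V\Phi_\chi(0)$. Each $\wh{Y_\chi}$ is real, since $Y$ is real and even. It follows that for $\chi\neq1$ the function $\wh{Y_\chi}/\wh\Lambda+Y_\chi(0)/n$ takes values in $[x_\chi-\ell_\chi,x_\chi+\ell_\chi]$, where
\[
x_\chi:=(V/2+1/n)\Phi_\chi(0),\qquad\ell_\chi:=V|\Phi_\chi(0)|/2+\epsilon_\chi.
\]
With $c:=2/nV$ we have $(1+c)\ell_\chi-|x_\chi|\leq2\epsilon_\chi$. Put $x_1=\ell_1=0$ and take $C$ from Lemma \ref{lem.repair}. Then $\|C\|_\infty=O(\lambda^{3/2}n^{36})=O(\lambda/n)$.

Finally let $b:=\|C\|_\infty+\|Y_1-\lambda g^2\|_*=O(\lambda/n)$, and define
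\[
\Psi(y,z):=\frac{Y(y,z)+\Lambda(y)\big(Y(0,z)/n+C(z)+b\big)}{1+1/n+2b}.
\]
This takes values in $[0,1]$. For $\chi\neq1$ the function $\Psi_\chi$ is definite because $|x_\chi+C_\chi|\geq\ell_\chi$, and $\wh{\Psi_1}\geq0$ by the choice of $b$. By (\ref{eq.Y}), both $\int\Psi$ and $\int\Psi^2$ equal $\lambda\int g^2+O(\lambda/n)$.
\end{proof}

\section{Proof of Theorem \ref{thm.almost}(2)}\label{sec.upper}

The signs will be corrected by Gauss sums. These cannot distinguish between proportional frequencies, so we first replace $\Gamma$ by a torus on which only primitive frequencies occur. (An integer vector is \emph{primitive} if its entries have greatest common divisor $1$.)

\begin{lemma}\label{lem.torus}
Let $\Gamma$ be elementary and $\tau>0$. For some $m$ there are trigonometric polynomials $(u_\chi)_{\chi\in\wh\Gamma}$ on $(\R/\Z)^m$, with real coefficients and $u_1=1$, such that
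\begin{enumerate}
\item $\sum_\chi u_\chi(\theta)\overline{\chi(z)}\geq0$ for all $\theta$ and $z$;
\item the spectra of the $u_\chi$ with $\chi\neq1$ are disjoint sets of primitive vectors;
\item $\|u_\chi\|_2^2\geq1-\tau$ for all $\chi$.
\end{enumerate}
\end{lemma}
\begin{proof}
By taking tensor products we may assume $\Gamma=\Z/q\Z$ with $q$ prime. Let $r(\theta)\in\Gamma$ be the integer nearest to $q\theta$, and put $w_j:=e(jr/q)$ for $j\in\Z/q\Z$. The Fourier coefficients of $w_j$ are real, are supported on $j+q\Z$, and are $O_q(1/|k|)$ at $k\neq0$.

Let $P_d$ denote averaging over translates by multiples of $1/d$. We claim that there is a $\beta=\beta(q)<1$ with $\|P_dw_j\|_\infty\leq\beta$ for all $j\neq0$ and $d\geq2$. If $d\geq q$ then $r$ takes each value at least $d/2q$ times on a progression $\theta+\frac1d\Z$, so $|P_dw_j|\leq1/2$. If $d<q$ then the increments of $r$ along the progression include both $\lfloor q/d\rfloor$ and $\lfloor q/d\rfloor+1$, as $d\nmid q$. So $P_dw_j(\theta)$ is an average of fewer than $q$ roots of unity of order dividing $q$, not all equal. This proves the claim.

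Let $v_j$ be the Fej\'er mean of $w_j$ of degree $m^2$, and put $V_j(\theta):=\prod_{i\leq m}v_j(\theta_i)$. The $V_j$ have disjoint spectra, and they satisfy (1) because the Fej\'er kernel is non-negative. Also $\|V_j\|_2^2=(1-O_q(m^{-2}\log m))^m\to1$ as $m\to\infty$. For $j\neq0$, M\"obius inversion writes the imprimitive part of $V_j$ as a signed sum of at most $m^2$ terms $\prod_i(P_dv_j)(\theta_i)$ with $d\geq2$. It is therefore bounded by $m^2\beta^m$. Take $m$ large, and for $j\neq0$ let $u_j$ be $1-qm^2\beta^m$ times the primitive part of $V_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.almost}(2)]
Let $n$ be large in terms of $\epsilon$. Take the tensor cube of the function from Proposition \ref{prop.model}, and call it $\Psi:\R^3\times\Gamma\to[0,1]$. Its coefficients are definite, $\wh{\Psi_1}\geq0$, and with $I:=\int\Psi=\Omega(n^{-300})$ we have $\int\Psi^2\geq(1-O(1/n))I$. Apply Lemma \ref{lem.torus} with $\tau=1/n$, and write
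\[
\sum_\chi\Psi_\chi(y)u_\chi(\theta)=a_0(y)+\sum_{s\in S}a_s(y)e(s\cdot\theta).
\]
By (1) this is an average of values of $\Psi$, so it lies in $[0,1]$. By (2), $S$ is a finite symmetric set of primitive vectors, $a_0=\Psi_1$, and each $a_s$ is a real multiple of some $\Psi_\chi$. As $a_{-s}=\overline{a_s}$, there are signs $\sigma_s=\sigma_{-s}$ with $\sigma_s\wh{a_s}\geq0$. By (3), $\sum_{s\in S\cup\{0\}}\int|a_s|^2\geq(1-O(1/n))I$.

Choose $b\in\Z^m$ such that $s\mapsto s\cdot b$ is injective on $S\cup\{0\}$. Two elements of $S$ are proportional only if they agree up to sign. So we may choose $b'\in\Z^m$ such that the rationals $r_s:=(s\cdot b')/(s\cdot b)$ are distinct, apart from $r_s=r_{-s}$. By Weil's bound, for $k$ distinct $r_i\in\F_p$ any given pattern of the Legendre symbols of $t+r_i$ occurs for $2^{-k}p+O_k(\sqrt p)$ values of $t$. Hence for every large prime $p$ there is a $t\in\F_p$ with $\big(\frac{t+r_s}{p}\big)=\sigma_s$ for all $s\in S$.

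For $x\in\F_p^3$ with $x_3\neq0$ put
\[
\theta(x):=\frac{((b'+tb)x_1^2-bx_2^2)x_3^{-1}}{p}\in(\R/\Z)^m,\qquad\phi_s(x):=e(s\cdot\theta(x)),
\]
and put $\phi_s(x):=0$ if $x_3=0$ and $s\in S$. Let $\phi_0:=1$. On $\Z^3$ define
\[
f(x):=\sum_{s\in S\cup\{0\}}a_s(x/p)\phi_s(x\bmod p).
\]
This is even, takes values in $[0,1]$, and is supported in $[-2p,2p]^3$.

\emph{The Fourier transform of $f$.} For $s\in S$, evaluating the Gauss sums in $x_1$ and $x_2$ gives
\[
\wh{\phi_s}(\zeta)=\sigma_sp\sum_{x_3\neq0}e\Big(\frac{x_3}{p}\Big(\frac{\zeta_2^2}{4(s\cdot b)}-\frac{\zeta_1^2}{4(s\cdot b)(t+r_s)}-\zeta_3\Big)\Big),
\]
the inner fractions being taken in $\F_p$. The sum is $p-1$ or $-1$, so $\sigma_s\wh{\phi_s}\geq-p$.

Let $A_s(\xi):=\sum_{x\in\Z^3}a_s(x/p)e(-x\cdot\xi)$. A positive definite function remains so on restriction to a lattice, so $A_0\geq0$ and $\sigma_sA_s\geq0$. Therefore
\begin{align*}
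\wh{f}(\xi)&=A_0(\xi)+\sum_{s\in S}\E_{\zeta\in\F_p^3}\wh{\phi_s}(\zeta)A_s(\xi-\zeta/p)\\
&\geq-p\sum_{s\in S}\E_\zeta\,\sigma_sA_s(\xi-\zeta/p)\geq-p\sum_{s\in S}\sum_{y\in\Z^3}|a_s(y)|=-O_n(p).
\end{align*}

\emph{The moments of $f$.} For $s\neq s'$ in $S\cup\{0\}$, the Gauss sum in $x_2$ shows that the transform of $\phi_s\overline{\phi_{s'}}$ is $O(p^{5/2})$ everywhere. Let $a$ be continuous and compactly supported. Approximating its periodization uniformly by trigonometric polynomials, we get $\sum_xa(x/p)\phi_s(x)\overline{\phi_{s'}(x)}=o(p^3)$. So as $p\to\infty$,
\begin{equation}\label{eq.moments}
\sum f=(I+o(1))p^3\quad\text{and}\quad\sum f(1-f)=O(Ip^3/n).
\end{equation}

Finally, transfer $f$ to $\Z$ by the homomorphism $x\mapsto x_1+(4p+1)x_2+(4p+1)^2x_3$. This is injective on the support of $f$ and creates no new values of $\wh{f}$. Reset $f(0)$ to $0$, which changes $\wh{f}$ by at most $1$. Then $f\in\mathcal{F}_\epsilon$ and $N(f)=\Omega(Ip^3)$ by (\ref{eq.moments}), while $M_\Z(f)=O_n(p)$.
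\end{proof}

\section{Concluding remarks}\label{sec.end}

Rounding the functions of \S\ref{sec.upper} produces sets, although it loses the power saving. What survives is that Chowla's conjecture fails at every large size. For the failure itself, priority belongs to the work reported in \cite{Epo}.

\begin{corollary}
For even $N\to\infty$ there are symmetric $A\subset\Z\setminus\{0\}$ with $|A|=N$ and $M_\Z(A)=o(\sqrt N)$.
\end{corollary}
\begin{proof}
Take $f$ from \S\ref{sec.upper}. It is supported in $[-L,L]$ with $L=(4p+1)^3$, and $\sum\min\{f,1-f\}\leq m$ for some $m\leq L$ of order $Ip^3/n$.

Spencer's theorem \cite{Spe} says that for $u\geq v$, any $u$ linear forms in $v$ variables with coefficients in $[-1,1]$ are simultaneously $O(\sqrt{v\log(2u/v)})$ at some vector of signs. Sample at $O(L)$ equally spaced points and use Bernstein's inequality. It follows that any $X\subset\{1,\dots,L\}$ has signs with $\|\sum_{x\in X}\pm\cos x\theta\|_\infty=O(\psi(|X|))$, where $\psi(v):=\sqrt{v\log(eL/v)}$.

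Move each value of $f$ slightly towards $\{0,1\}$ to make it dyadic, and then remove binary digits starting from the last. At digit $j$, let $X$ be the set of $x>0$ where $f$ is an odd multiple of $2^{-j}$, so that $|X|\leq2^jm$. Alter $f$ on $X\cup-X$ by $2^{-j}$ times Spencer's signs or their negatives. By concavity, one of these two choices does not increase $\sum\min\{f,1-f\}$. The total change in $\wh{f}$ is $O(\sum_j2^{-j/2}\psi(m))=O(\psi(m))$.

As $I=\Omega(n^{-300})$, we obtain $A$ with $|A|\sim Ip^3$ and $M_\Z(A)=O(\sqrt{|A|n^{-1}\log n})$. Given a large $N$, choose $p$ so that $0\leq N-|A|=o(N)$. Difference sets of Sidon sets, padded slightly, give symmetric sets of every even size $k$ with $M_\Z=O(\sqrt k)$. Adjoin a dilate of such a set, of size $N-|A|$ and disjoint from $A$. Since $n$ was arbitrary, the result follows.
\end{proof}

The least value of $M_\Z(A)$ over sets of size $N$ thus lies between $\Omega(N^{1/3})$ and $o(N^{1/2})$, and we have not been able to close this gap. By Theorem \ref{thm.almost}, an argument giving a better lower bound cannot tolerate an $\ell^2$ perturbation of $1_A$ of any fixed relative size.

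\begin{problem}
Is there a $c>0$ for which there are arbitrarily large symmetric sets $A\subset\Z$ with $M_\Z(A)=O(|A|^{1/2-c})$? Can one take $c=1/6$?
\end{problem}

For symmetric $A\subset\Z/p\Z$ with $2\leq|A|\leq(p+1)/2$, Theorem \ref{thm.general} gives the exponent $1/4$. When $|A|=(p+1)/2$, Sanders \cite{San} remarks without giving details that $1/3$ can be reached. Our \S\ref{sec.square} needs a connected dual group and does not apply to that case.

\begin{thebibliography}{HKCSS94}

\bibitem[Bed25]{Bed} B.~Bedert, \emph{Polynomial bounds for the Chowla cosine problem}, arXiv:2509.05260.

\bibitem[Bou86]{Bou} J.~Bourgain, \emph{Sur le minimum d'une somme de cosinus}, Acta Arith. 45 (1986), 381--389.

\bibitem[Cho65]{Cho} S.~Chowla, \emph{Some applications of a method of A.~Selberg}, J. Reine Angew. Math. 217 (1965), 128--132.

\bibitem[dC00]{dC} D.~de Caen, \emph{Large equiangular sets of lines in Euclidean space}, Electron. J. Combin. 7 (2000), R55.

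\bibitem[dLKK77]{dLKK} K.~de Leeuw, J.-P.~Kahane and Y.~Katznelson, \emph{Sur les coefficients de Fourier des fonctions continues}, C. R. Acad. Sci. Paris 285 (1977), A1001--A1003.

\bibitem[Epo26]{Epo} Epoch AI, \emph{Chowla's cosine problem}, FrontierMath open problems, solution update crediting GPT-6.2 Astra, \texttt{epoch.ai/frontiermath/open-problems/chowla-cosine}.

\bibitem[Fou77]{Fou} J.~J.~F.~Fournier, \emph{Sharpness in Young's inequality for convolution}, Pacific J. Math. 72 (1977), 383--397.

\bibitem[HKCSS94]{HKCSS} A.~R.~Hammons, P.~V.~Kumar, A.~R.~Calderbank, N.~J.~A.~Sloane and P.~Sol\'e, \emph{The $\Z_4$-linearity of Kerdock, Preparata, Goethals, and related codes}, IEEE Trans. Inform. Theory 40 (1994), 301--319.

\bibitem[JMTZ25]{JMTZ} Z.~Jin, A.~Milojevi\'c, I.~Tomon and S.~Zhang, \emph{From small eigenvalues to large cuts, and Chowla's cosine problem}, arXiv:2509.03490.

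\bibitem[Ruz04]{Ruz} I.~Z.~Ruzsa, \emph{Negative values of cosine sums}, Acta Arith. 111 (2004), 179--186.

\bibitem[San10]{San} T.~Sanders, \emph{Chowla's cosine problem}, Israel J. Math. 179 (2010), 1--28.

\bibitem[Sha26]{Sha} A.~Shankar, \emph{A quarter-power bound for Chowla's cosine problem}, arXiv:2611.11144.

\bibitem[Spe85]{Spe} J.~Spencer, \emph{Six standard deviations suffice}, Trans. Amer. Math. Soc. 289 (1985), 679--706.

\bibitem[Ste70]{Ste} E.~M.~Stein, \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}, Princeton University Press, 1970.

\bibitem[Yip26]{Yip} F.~Yip, \emph{Lower bounds for the magnitude of the minimum eigenvalue of graphs with applications to MaxCut and Chowla's cosine problem}, arXiv:2610.01657.

\end{thebibliography}

\end{document}
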